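\documentclass[10pt,a4paper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\WMin}{\textsc{Weighted MinCSP}$(\Gamma)$}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\last}{\mathrm{last}}
\newcommand{\opt}{\mathrm{opt}}

\title{Beyond the Boolean domain: A parameterized dichotomy\\ for weighted conservative MinCSP with equality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \WMin{} one has to make an instance over a constraint language $\Gamma$ satisfiable by deleting at most $k$ constraints of bounded total weight. Flow-augmentation led to a classification of this problem, parameterized by $k$, on the two-element domain. We give a classification on every finite domain, for all finite languages that contain equality and the unary relations. The problem is fixed-parameter tractable if $\Gamma$ has a majority polymorphism and satisfies an explicit condition on $5$-ary polymorphisms. Otherwise it is $W[1]$-hard.

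The algorithm uses a form of flow-augmentation for cuts that need not be minimal, and a local search after which every obstruction to satisfiability is witnessed by a single walk. As an application, \textsc{Weighted Min-2-Lin} over $\mathbb{Z}_{p^e}$ is fixed-parameter tractable for every prime power $p^e$, even with lists.
\end{abstract}

\section{Introduction}

Many graph separation problems ask us to repair an unsatisfiable system of constraints with few deletions. Fix a finite set $\Gamma$ of relations over a finite domain $D$. The input to \WMin{} is an instance $I$ of the constraint satisfaction problem over $\Gamma$, a positive integer weight for every constraint, and integers $k$ and $\omega_0$. The question is whether $I$ can be made satisfiable by deleting at most $k$ constraints of total weight at most $\omega_0$. The parameter is $k$. Suitable languages give the weighted versions of \textsc{$st$-Cut}, \textsc{Almost 2-SAT}, \textsc{$\ell$-Chain SAT}, and \textsc{Multiway Cut} with a fixed number of terminals.

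Kim, Kratsch, Pilipczuk, and Wahlstr\"om introduced directed flow-augmentation~\cite{FA1} to attack such problems. They then used it to classify all Boolean languages, with and without weights~\cite{FA3}. For larger domains, progress has come one problem at a time, and a general classification is a stated long-term goal~\cite{DJOOW24}. Even for two-variable equations over $\mathbb{Z}_{p^e}$, fixed-parameter tractability of the unweighted problem was proved only in 2026~\cite{DJOOW26}.

A language is \emph{conservative} if it contains all unary relations, so that variables may be given lists. Conservative languages were a major intermediate step in the classical classifications of CSPs and valued CSPs~\cite{Bul11,KZ13}. We settle \WMin{} for all conservative languages that contain equality, over every finite domain.

The criterion is algebraic. A \emph{majority} operation satisfies $m(x,x,y)=m(x,y,x)=m(y,x,x)=x$. We call a $5$-ary polymorphism $f$ of $\Gamma$ a \emph{selector} if
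\[ f(x,x,y,y,x)=x \quad\text{and}\quad f(x,x,y,y,y)=y \qquad\text{for all } x,y\in D. \]

\begin{definition}
A language $\Gamma$ is \emph{tame} if the following two conditions hold.
\begin{itemize}
\item[(T1)] $\Gamma$ has a majority polymorphism.
\item[(T2)] For every $R\in\Gamma$, all $r_{00},r_{01},r_{10},r_{11}\in R$, and every tuple $\tau$ over $D$ of the same arity, there is a selector $f$ such that
\[ f(r_{00},r_{01},r_{10},r_{11},\tau)\in R \quad\text{or}\quad f(r_{00},r_{10},r_{01},r_{11},\tau)\in R. \]
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a finite conservative language over a finite domain that contains the equality relation. If $\Gamma$ is tame, then \WMin{} can be solved deterministically in time $g(k)\cdot n^{\Oh(1)}$, where $n$ is the input size and $g$ is computable. Otherwise, \WMin{} is $W[1]$-hard.
\end{theorem}

Tameness is a finite condition, so it is decidable. Informally, (T2) says that deleting one constraint cannot pay for two independent choices. It plays the part that $2K_2$-freeness plays in~\cite{FA3}.

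Theorem~\ref{thm:main} is not a classification of all finite-domain problems. It leaves open the languages that are not conservative or lack equality, and its hardness half uses weights. The hardness half needs only equality and the singleton relations, and the algorithm applies to every subset of a tame conservative language.

\paragraph{Applications}
Tameness can often be checked by hand. In Section~\ref{sec:app} we obtain the following extension of the algorithm of Dabrowski, Jonsson, Ordyniak, Osipov, and Wahlstr\"om~\cite{DJOOW26} to weights and lists.

\begin{corollary}\label{cor:lin}
Let $p^e$ be a prime power. If $\Gamma$ consists of all equations $ax+by=c$ over $\mathbb{Z}_{p^e}$ and all unary relations, then \WMin{} is FPT.
\end{corollary}

\paragraph{Outline of the algorithm}
Propagating sets of values along walks defines a directed graph in which every $st$-path is an obstruction, and every constraint owns a bundle of arcs. Three difficulties separate this cut problem from an algorithm.

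First, there are obstructions that no walk detects, such as odd cycles far from all fixed variables. In Section~\ref{sec:lists} we compute lists that preserve the sought solution and under which walks detect everything.

Second, the cut defined by an optimal assignment need not be minimal. The sides of a minimal cut inside it need not agree with the assignment. In Section~\ref{sec:cuts} we prove a version of flow-augmentation whose flow paths do agree with it.

Third, the arcs of one bundle may lie on several flow paths, and these paths may order the constraints in unrelated ways. In Section~\ref{sec:algo} we use (T2) to discard candidates until no two orders form a large grid. Dynamic programming then finishes the job.

\paragraph{Earlier work}
The plan of turning a cut into a choice of one arc on each of a few paths is from~\cite{FA1}. We do not use the theorem of~\cite{FA1} itself. Removing grids by an irrelevant-vertex argument and then exploiting bounded twin-width~\cite{BKTW22} is the strategy of Hatzel et al.~\cite{HJL23} for \textsc{Directed Multicut} with three terminal pairs. The resulting problems with few variables are studied algebraically in~\cite{JLVW26}. Our dynamic program follows Guillemot and Marx~\cite{GM14}. Lemma~\ref{lem:decisive} uses absorption arguments in the style of~\cite{DK08,BK12}, and Lemma~\ref{lem:order} uses iterative compression~\cite{RSV04}. The hardness reduction adapts the paired-cut construction of Marx and Razgon~\cite{MR09} and its weighted variants in~\cite{FA3}.

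\section{Preliminaries}

\subsection{Constraints and polymorphisms}

A \emph{constraint} is an expression $R(x_1,\ldots,x_r)$ with $R\in\Gamma$ and $r\ge1$; variables may repeat. An \emph{instance} is a finite multiset of constraints. Let $d$ be the maximum arity in $\Gamma$. We write $u[i]$ for the $i$-th entry of a tuple $u$, and
\[ R_i=\{u[i]\mid u\in R\},\qquad R_{ij}=\{(u[i],u[j])\mid u\in R\}. \]
For $A\subseteq D$ and $Q\subseteq D^2$, let $A+Q=\{y\mid (x,y)\in Q\text{ for some }x\in A\}$. A \emph{list function} $L$ assigns a subset of $D$ to every variable. A solution of $(I,L)$ is a solution of $I$ with all values in the lists.

A \emph{polymorphism} is an operation on $D$ that, applied coordinatewise, preserves every relation of $\Gamma$. It then preserves all relations obtained by conjunction and projection. If $\Gamma$ is conservative, it preserves all lists as well.

\begin{theorem}[\cite{BP75,JCC98}]\label{thm:BP}
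If a relation $R$ is preserved by a majority operation, then $u\in R$ if and only if $(u[i],u[j])\in R_{ij}$ for all $i,j$. Instances whose relations are preserved by a fixed majority operation can be solved in polynomial time.
\end{theorem}

A quantity is \emph{bounded} if it is at most a computable function of $\Gamma$ and the parameter under discussion. To \emph{guess} an object means to branch over all options.

\subsection{Walks and the statement graph}

A constraint $R(x_1,\ldots,x_r)$ and positions $i,j$ give a \emph{step} from $x_i$ to $x_j$ with relation $R_{ij}$. We allow $i=j$ and call such a step \emph{unary}. A \emph{walk} is a sequence of variables $v_0,\ldots,v_\ell$, $\ell\ge0$, joined by steps. Walks can be concatenated and reversed. A \emph{realization} is a sequence of values $a_h\in L(v_h)$ that satisfies the relation of every step. Different occurrences of a variable may receive different values. The pair $(I,L)$ is \emph{consistent} if every walk has a realization.

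The \emph{statement graph} $H(I,L)$ has nodes $s$, $t$, and $[v,A]$ for every variable $v$ and every $A\subseteq D$. It has the following arcs.
\begin{itemize}
\item For every constraint $c=R(x_1,\ldots,x_r)$ and all $i,j,A$, there is an arc $[x_i,A]\to[x_j,A+R_{ij}]$ with relation $R_{ij}$. This arc is \emph{soft}, \emph{belongs} to $c$, and has \emph{shape} $(i,j,A)$.
\item For all $v$ and $A$, there is a \emph{list arc} $[v,A]\to[v,A\cap L(v)]$. Its relation is equality on $L(v)$.
\item For all $v$, there are arcs $s\to[v,D]$ and $[v,\emptyset]\to t$.
\end{itemize}
At most $\Delta:=d^2 2^{|D|}$ arcs belong to one constraint. Following a walk in this graph computes the set of last values of its realizations. Hence $(I,L)$ is consistent if and only if $H(I,L)$ has no $st$-path.

Given an assignment $\alpha$, let $X_\alpha$ consist of $s$ and all nodes $[v,A]$ with $\alpha(v)\in A$. These nodes are \emph{true} and the others are \emph{false}. An arc from $[u,A]$ to $[v,A']$ with relation $Q$ is \emph{dirty} if $(\alpha(u),\alpha(v))\notin Q$. Every arc that leaves $X_\alpha$ is dirty.

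\subsection{Color-coding and grids}

\begin{theorem}[\cite{NSS95}, see~\cite{book}]\label{thm:cc}
Given a set $V$ and an integer $N$, one can compute in time $2^{\Oh(N\log|D|)}|V|^{\Oh(1)}$ a family of functions $V\to D$ such that every partial function defined on at most $N$ elements extends to a member of the family.
\end{theorem}

We use the product Ramsey theorem~\cite{GRS90} in the following form. Color the ordered triples of entries of a sufficiently large square array with a given number of colors. Then there is a square subarray of any prescribed size that is \emph{homogeneous}: the color of a triple depends only on the order relations among its row indices and among its column indices. The required size is computable.

Two linear orders on one set form a \emph{$g$-grid} if each can be split into $g$ intervals so that all $g^2$ intersections are nonempty.

\begin{theorem}[Marcus and Tardos~\cite{MT04}]\label{thm:MT}
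There is a computable $c_g$ with the following property. If two orders form no $g$-grid, then among $n_1$ disjoint intervals of the first and $n_2$ disjoint intervals of the second, at most $c_g(n_1+n_2)$ pairs intersect.
\end{theorem}

\begin{theorem}[Guillemot and Marx~\cite{GM14}]\label{thm:GM}
An occurrence of a given pattern in a permutation can be found, if one exists, in FPT time parameterized by the length of the pattern.
\end{theorem}

\section{Two Tools for Directed Cuts}\label{sec:cuts}

In this section $H$ is an arbitrary directed graph and $X$ is an unknown set of nodes with $s\in X$ and $t\notin X$. Nodes in $X$ are again called true, and the others false.

\subsection{Flow-augmentation without minimality}

Assume that no arc enters $s$ or leaves $t$, and that some arcs not incident with $s$ or $t$ are soft. A \emph{ruler} is a sequence of distinct nodes from $s$ to $t$, in which some consecutive pairs are joined by designated soft arcs, its \emph{ticks}. Other consecutive pairs may be joined by designated paths of $H$, its \emph{shortcuts}. The shortcuts of one ruler are arc-disjoint. A \emph{ruler system} is a list of rulers, no two of which share a tick. We always count $s$ and $t$ as ruler nodes.

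A set $Y$ with $s\in Y$ and $t\notin Y$ is \emph{closed} if it meets every ruler in a prefix followed by a tick of that ruler, and no other arc of $H$ leaves $Y$. Closed sets are preserved by union and intersection. So if a tick leaves some closed set, there is a smallest and a largest such set. Both can be computed by a reachability search, and both grow as the tick moves along its ruler.

An ordered pair of ticks $(e,e')$ is a \emph{conflict} if a path without ticks, possibly trivial, leads from a node before $e$ on its ruler to a node after $e'$ on its ruler. Here the tail of a tick is before it and the head is after it. If we choose one tick on every ruler and there is no conflict among them, then the chosen ticks form an $st$-cut, provided that there is at least one ruler. Indeed, the nodes reachable without ticks from the chosen prefixes form a closed set.

\begin{lemma}\label{lem:rulers}
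Given $H$ and $K$, one can list in FPT time, parameterized by $K$, ruler systems of at most $K$ rulers each, with the following property. If at most $K$ arcs leave $X$, all of them soft, then for one of the systems:
\begin{itemize}
\item[(a)] some closed set $X^*$ contains exactly the same ruler nodes as $X$;
\item[(b)] using only ticks and shortcuts, every true ruler node can be reached from $s$ through true ruler nodes, and every false ruler node can reach $t$ through false ruler nodes.
\end{itemize}
\end{lemma}
\begin{proof}
We add rulers one at a time. We maintain (b) and the invariant that on every ruler the true nodes form a prefix followed by a tick. That tick leaves $X$, so there are at most $K$ rounds. If no path without ticks leads from a true ruler node to a false one, we stop. The nodes reachable without ticks from the true ruler nodes then form the set $X^*$.

Otherwise, guess rulers $P$ and $P'$ that contain the two ends of such a path. In the first round, both are the sequence $(s,t)$. For $x$ on $P$, let $\last(x)$ be the last node of $P'$ reachable from $x$ without ticks, if there is one. Let $x_1,x_2,\ldots$ be the nodes of $P$ at which $\last$ is later than all its earlier values, and let $y_l=\last(x_l)$. Fix a path $D_l$ without ticks from $x_l$ to $y_l$. These paths are node-disjoint, since if $D_l$ met $D_{l'}$ with $l<l'$, then $x_l$ would reach $y_{l'}$. By the choice of $P$ and $P'$, there is an index $l^*$ with $x_{l^*}$ true and $y_{l^*}$ false.

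Fewer than $K$ other paths $D_l$ contain an arc leaving $X$. Guess at most $K$ bits of $l^*$, with their positions, that distinguish $l^*$ from all those indices. Keep only the paths whose index has these bits. A kept path before $D_{l^*}$ starts at a true node, so all its nodes are true. A kept path after $D_{l^*}$ ends at a false node, so all its nodes are false.

The path $D_{l^*}$ may cross $X$ several times. Number its arcs $0,1,\ldots$, and pad their number to a power of two with loops at $y_{l^*}$. Run a binary search, always keeping the half that starts at a true node and ends at a false one. The search ends with an arc $e$ leaving $X$. A discarded half before $e$ has two true ends, and a discarded half after $e$ has two false ends. At most $K$ discarded halves contain both true and false nodes, since each of them contains an arc leaving $X$. Guess the bits of the number of $e$ that separate it from these halves, with their positions.

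On every kept path, number the arcs from $0$ and declare as ticks the soft arcs whose number has the guessed bits. The new ruler lists $s$, the ends of the kept paths and of these ticks in their natural order, and $t$. The remaining subpaths of the kept paths are its shortcuts. All its nodes before $e$ are true, and all after $e$ are false. Property (b) is preserved because $x_l$ and $y_l$ lie on earlier rulers.

There are $(K\log|H|)^{\Oh(K^2)}$ branches in total, which is at most a bounded multiple of $|H|$.
\end{proof}

\subsection{Finding a linked pair}

A pair $(T,F)$ of node sets is \emph{$q$-linked} if at least $q$ arcs leave every set that contains $T$ and avoids $F$. We want a $q$-linked pair with $T$ true and $F$ false. Guessing $q$ arcs would cost $|H|^q$. The next lemma avoids this cost, and it assumes no upper bound on the number of arcs leaving $X$. Here $s$ and $t$ may be any two nodes.

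A \emph{bridge} is a path whose first node is reachable from $s$ in $H[X]$ and whose last node can reach $t$ in $H-X$.

\begin{lemma}\label{lem:linked}
There is a computable function $M$ with the following property. Given $H,s,t,q$, one can list in FPT time, parameterized by $q$, a family of $q$-linked pairs $(T,F)$ with $|T|,|F|\le 15q+1$. If $X$ has $M(q)$ arc-disjoint bridges, then some listed pair has $T\subseteq X$ and $F\cap X=\emptyset$.
\end{lemma}
\begin{proof}
Linkedness can be tested by a flow computation. It therefore suffices to find a suitable pair by guessing a constant number of nodes and making a bounded number of choices among boundedly many options. Let bridge $l$ lead from $u_l$ to $v_l$. Fix a path of true nodes from $s$ to $u_l$ and a path of false nodes from $v_l$ to $t$. In the analysis we discard bridges a bounded number of times, using the pigeonhole principle or Ramsey's theorem. We choose $M(q)$ large enough for all these steps.

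\medskip\noindent\emph{Rounds.}
Start with $T=\{s\}$ and $F=\{t\}$. Compute a maximum family of arc-disjoint $st$-paths, the \emph{rails}. The graph will receive new arcs from $s$ to $T$ and from $F$ to $t$. Such arcs never leave a set that contains $T$ and avoids $F$. So we are done if there are at least $q$ rails. Assume there are fewer.

In the residual graph, let $B(u)$ be the set of nodes that reach $u$, and $A(u)$ the set of nodes reachable from $u$. Every rail meets $B(u)$ in a suffix, and every arc entering $B(u)$ lies on a rail. The \emph{entries} of $B(u)$ are $s$ and the first nodes of the rails in $B(u)$. The \emph{exits} of $A(u)$ are defined symmetrically. There are at most $q$ of each. Let $x_l$ be the first node of $B(u_l)$ on the true path of bridge $l$. Let $y_l$ be the last node of $A(v_l)$ on its false path. Then $x_l$ is an entry and $y_l$ is an exit.

Suppose that $x_l$ is the same node $x$ for many bridges, and keep only these. They all start in $A(x)$, and fewer than $q$ of them leave it. So one ends in $A(x)$, and its false path contains an exit $y$ of $A(x)$. Add $x$ to $T$ and $y$ to $F$, and add the arcs $s\to x$ and $y\to t$. The maximum flow increases, and we start a new round. The case where many $y_l$ coincide is symmetric. There are at most $q$ rounds. To carry them out, the algorithm guesses the two ends of one bridge that survives all of them, and then chooses an entry and an exit in each round.

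\medskip\noindent\emph{The remaining case.}
Now we may assume that the nodes $x_l$ are distinct and different from $s$, and that each is the first node of one fixed rail $P$ in $B(u_l)$. We assume the symmetric property for the nodes $y_l$ and a rail $P'$. Choose a residual path from $x_l$ to $u_l$ for every $l$. These paths are node-disjoint: if two of them met and $x_l$ preceded $x_{l'}$, then $x_l\in B(u_{l'})$. The same holds for residual paths from $v_l$ to $y_l$. Let $\widetilde H$ be the current graph together with the reversed rail arcs. We obtain walks from $x_l$ to $y_l$ in $\widetilde H$ that together use every arc at most three times.

Call a node $p\ne s$ of $P$ \emph{sharp} if it is the first node of $P$ in $B(p)$. Every $x_l$ is sharp. For sharp $p$ we have $s\notin B(p)$ and $t\in B(p)$, and the sets $B(p)$ decrease along $P$. Let $z_g(p)$ be the first node of a rail $g$ in $B(p)$. For sharp $p<p'$, say that $g$ \emph{feeds} the interval $[p,p']$ if some path from $z_g(p)$ to $p'$ has all its nodes but the last in $B(p)\setminus B(p')$. Then $g$ also feeds every larger interval with sharp ends, since we may prepend a part of $g$ and append a part of $P$.

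Let $p<x_l$ be sharp. The true path to $x_l$ enters $B(p)$ for the last time at some node $z_g(p)$, and it avoids $B(x_l)\subseteq B(u_l)$ until $x_l$. Thus
\begin{equation}\label{eq:feed}
z_g(p)\text{ is true and } g \text{ feeds } [p,x_l].
\end{equation}
Number the bridges along $P$. Color a pair $l<l'$ with the set of rails $g$ that satisfy~\eqref{eq:feed} for $p$ and $x_{h+1}$, for some $l\le h<l'$ and some sharp $p\in[x_h,x_{h+1})$. By Ramsey's theorem, keep many bridges all of whose pairs have the same color $G$. Let $p^-$ and $p^+$ be the first and the last remaining node $x_l$. Then every rail of $G$ feeds the interval between any two remaining nodes $x_l$. Moreover, for every sharp $p\in[p^-,p^+)$, some $z_g(p)$ with $g\in G$ is true.

The algorithm guesses $P$, $G$, $p^-$, and $p^+$. Put $p_0=p^-$. Let $p_{h+1}$ be the first sharp node in $(p_h,p^+]$ such that all rails of $G$ feed $[p_h,p_{h+1}]$, as long as there is one. This splits $[p^-,p^+]$ into \emph{blocks}, where block $h$ starts at $p_h$. By the greedy choice, every block contains at most one remaining $x_l$. For $h\ge1$, choose a true node $z_g(p_{h-1})$ with $g\in G$ as the \emph{anchor} of block $h$. It reaches every node of the block, first through $B(p_{h-1})\setminus B(p_h)$ and then along the block. Such routes for distinct blocks use every arc at most twice. Define blocks and false anchors on $P'$ symmetrically, discarding further bridges.

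If $14q+2$ bridges remain, then $\widetilde H$ has $14q$ paths from distinct anchored blocks of $P$ to distinct anchored blocks of $P'$ that use every arc at most three times. The algorithm finds such paths by a flow computation. It guesses the anchors of their blocks, each among at most $q$ options, and adds them to $T$ and $F$. We now have $14q$ walks from $T$ to $F$ that use every arc of $\widetilde H$ at most seven times. So at least $2q$ arcs of $\widetilde H$ leave any set that contains $T$ and avoids $F$. Every rail leaves such a set more often than it enters it. Hence at least $q$ of these arcs are arcs of $H$.
\end{proof}

\section{Lists for Which Walks Suffice}\label{sec:lists}

In this section $\Gamma$ is conservative and has a majority polymorphism $m$.

Fix an order $v_1,\ldots,v_n$ of the variables of $I$. Let $I[j]$ be obtained by projecting every constraint onto the positions that hold variables among $v_1,\ldots,v_j$. Constraints with no such position are dropped. Let $W(v_j)$ be the set of values that $v_j$ takes in solutions of $I[j]$. A solution $\beta$ of $I[j]$ restricts to a solution of $I[i]$ for $i\le j$, so $\beta(v_i)\in W(v_i)$.

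A variable $v$ is an \emph{exception} of an assignment $\alpha$ if $\alpha(v)\notin W(v)$. A list function $L$ is \emph{admissible} if every $L(v)$ is a singleton or consists of $W(v)$ and at most one more value. A \emph{relaxation} of $I$ is obtained by deleting some constraints $R(x_1,\ldots,x_r)$ and adding some of their unary projections $R_i(x_i)$. The sets $W(v)$ always refer to $I$, and not to its relaxations.

\subsection{Admissible lists}

\begin{lemma}\label{lem:decisive}
Let $J$ be a relaxation of $I$ and let $L$ be admissible. If $(J,L)$ is consistent, then it has a solution.
\end{lemma}
\begin{proof}
Call a variable \emph{fixed} if its list is a singleton. For $j=n,\ldots,1$, we fix $v_j$ to a value from its list and preserve consistency. At the end, all binary projections of all constraints are satisfied, and Theorem~\ref{thm:BP} gives a solution.

Let $v=v_j$ be unfixed. For $w\in W(v)$, let $\beta_w$ be a solution of $I[j]$ with $\beta_w(v)=w$. Every unfixed variable $u$ is among $v_1,\ldots,v_j$, and $\beta_w(u)\in L(u)$.

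A \emph{leg} is a walk from a fixed variable to $v$ whose other variables are unfixed. Its \emph{set} consists of the last values of its realizations. Any two such sets intersect, because one leg followed by the reverse of the other is a walk. Moreover, if $A$ is the set of a leg, then
\begin{equation}\label{eq:absorb}
m(x,y,w),\ m(x,w,y),\ m(w,x,y)\in A\qquad\text{for all }x,y\in A,\ w\in W(v).
\end{equation}
Indeed, $\beta_w$ gives values along the leg that satisfy all steps, with some first value that need not be in its list. Apply $m$ to this sequence and to realizations ending in $x$ and $y$. The latter two agree at the fixed variable, so the result is a realization.

After $v$ is fixed, we may split any walk at its fixed variables. So we only have to realize walks that start at $v$ and have no fixed inner variable.

\medskip\noindent\emph{Case 1: every two sets of legs, equal or not, have a common value in $W(v)$.}
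Then all of them have a common value $w\in W(v)$. This follows by induction on the number of sets: given at least three sets, choose $w_1,w_2,w_3\in W(v)$ with $w_i$ in all sets except possibly the $i$-th, and apply~\eqref{eq:absorb} to $m(w_1,w_2,w_3)$. Fix $v$ to $w$. A walk from $v$ to another fixed variable is a reversed leg, so it is realizable. All other walks in question are realized by $\beta_w$.

\medskip\noindent\emph{Case 2: there are legs $\rho_A,\rho_B$ with sets $A,B$ such that $A\cap B\cap W(v)=\emptyset$.}
Then $L(v)=W(v)\cup\{a\}$ and $A\cap B=\{a\}$. We claim that
\begin{equation}\label{eq:between}
m(x,y,a)=a\qquad\text{for all }x\in A,\ y\in B.
\end{equation}
This is clear if $a\in\{x,y\}$. Otherwise $x,y\in W(v)$, and~\eqref{eq:absorb} puts the result in $A\cap B$.

Next we show, with the list of $v$ still unchanged, that every walk from $v$ has a realization starting with $a$. Let $\rho$ be a walk from $v$, and let $\sigma$ be empty or a unary step at its last variable. Suppose some sequence starting with $a$ realizes $\rho$, except that its last value may lie outside the list. The walk $\rho_A\,\rho\,\sigma\,\rho^{-1}\rho_B^{-1}$ is realizable. So $\rho$ has realizations from some $x\in A$ and some $y\in B$ with a common last value that is allowed by $\sigma$. Applying $m$ to the three sequences gives a realization of $\rho\sigma$ starting with $a$.

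Now use induction on the length. To extend a walk by a step with relation $R_{ih}$, first apply the observation with $\sigma$ the unary step at position $i$. The last value then lies in $R_i$, so it extends along the step. Then apply the observation to the longer walk with $\sigma$ empty.

Fix $v$ to $a$. It remains to treat a walk $\rho$ from $v$ to $v$. Apply the previous paragraph to $\rho\rho_A^{-1}$, $\rho\rho_B^{-1}$, and $\rho^{-1}$. This gives realizations of $\rho$ with ends $(a,x)$, $(a,y)$, and $(h,a)$, where $x\in A$ and $y\in B$. By~\eqref{eq:between}, applying $m$ gives one with ends $(a,a)$.
\end{proof}

\subsection{Computing a good order}

An order is \emph{$N$-good} for $I$ if the following holds for every set $Z$ of at most $k$ constraints and every assignment $\pi$ to at most two variables: if $\pi$ extends to a solution of $I-Z$, then it extends to one with at most $N$ exceptions.

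\begin{lemma}\label{lem:order}
There is a bounded $N$ such that an $N$-good order can be computed in FPT time.
\end{lemma}
\begin{proof}
Put
\[ K=\Delta k+1,\qquad N_0=(|D|+1)dK,\qquad q=\Delta K+4^{|D|}(N_0+1),\qquad p=30q+4. \]
The value of $N$ will depend only on $q$ and $|D|$. We insert the constraints one at a time. With no constraints, every order is good. So suppose that we have an $N$-good order for $I'$, and that $I$ has one more constraint. The old order is used only in the following subroutine.

\begin{claim}\label{cl:oracle}
Let $\pi$ assign at most $p$ variables, and suppose that it extends to a solution of $I-Z$ for some $|Z|\le k$. Then in FPT time we can extend $\pi$ to an assignment that violates at most $K$ constraints of $I$.
\end{claim}
\begin{proof}
Work with $I'$ and its order. For every restriction of $\pi$ to at most two variables, take an extension that solves $I'-Z$ and has at most $N$ exceptions. Let $E$ be the union of their sets of exceptions. The solutions of $I'-Z$ with no exception outside $E$ are preserved by $m$. By Theorem~\ref{thm:BP}, one of them extends $\pi$.

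Since $|E|$ is bounded, Theorem~\ref{thm:cc} lets us guess an admissible $L$ that contains this solution and fixes the variables of $\pi$. Then $H(I',L)$ has an $st$-cut of at most $\Delta k$ soft arcs. Compute such a cut and delete the constraints to which its arcs belong. By Lemma~\ref{lem:decisive} the rest is satisfiable within $L$, and we find a solution in polynomial time.
\end{proof}

Take any order for $I$. We improve it by local search with potential $\sum_v|W(v)|$. Suppose that an assignment $\beta$ violates at most $K$ constraints and has more than $N_0$ exceptions. Move the at most $dK$ variables of the violated constraints to the end of the order. For every other variable $v$, the new set $W(v)$ contains the old one, and it also contains $\beta(v)$. The potential gains more than $N_0-dK=|D|dK$ from these variables and loses at most $|D|dK$ on the moved ones. Hence there are at most $|D|n$ improvements.

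It remains to find such a $\beta$ whenever the current order is not $N$-good. Let $(Z,\pi)$ witness the failure. Let $H^*$ be the statement graph of $I$ in which the variables of $\pi$ are fixed and the others have list $D$. Add an \emph{extra arc at $v$} from $[v,A]$ to $[v,A']$ whenever $A\cap W(v)\subseteq A'$. There are at most $4^{|D|}$ extra arcs at $v$. They can leave a set $X_\beta$ only if $v$ is an exception of $\beta$.

Let $\alpha$ be a solution of $I-Z$ that extends $\pi$ and has an inclusion-wise minimal set of exceptions. It has more than $N$ of them.

\begin{claim}
If $N$ is large enough, then for some true node $s'$ and false node $t'$ in place of $s$ and $t$, the set $X_\alpha$ has $M(q)$ arc-disjoint bridges in $H^*$.
\end{claim}
\begin{proof}
Let $v$ be an exception that is not assigned by $\pi$. Fix the variables of $\pi$, give $v$ the list $W(v)$, and give every other variable $u$ the list $W(u)\cup\{\alpha(u)\}$. By the minimality of $\alpha$, the instance $I-Z$ has no solution with these lists. By Lemma~\ref{lem:decisive}, its statement graph contains an $st$-path $\rho_v$. This is a path of $H^*$, and it leaves $X_\alpha$ only by extra arcs at $v$. So it consists of at most $2^{|D|+1}$ \emph{runs}, that is, maximal subpaths whose nodes are all true or all false.

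By Ramsey's theorem, select paths $\rho_0,\ldots,\rho_{M(q)+1}$ with the same number of runs and the following property. For $l<l'$, whether run $h$ of $\rho_l$ meets run $h'$ of $\rho_{l'}$ depends only on $(h,h')$. Call an index \emph{shared} if it occurs in a pair $(h,h')$ for which the runs meet. The first and last indices are shared because of $s$ and $t$. So there are shared indices $h<h'$, with no shared index between them, such that run $h$ is true and run $h'$ is false.

For $1\le l\le M(q)$, take the subpath of $\rho_l$ from the end of run $h$ to the start of run $h'$. Its inner nodes lie on no other selected path. If it has no inner node, it is an extra arc at its own exception. So these subpaths are arc-disjoint.

Since $h$ is shared, the $h$-th runs of $\rho_1,\ldots,\rho_{M(q)}$ all meet one fixed run of $\rho_0$ or of $\rho_{M(q)+1}$. That run is true, and we let $s'$ be its first node. Symmetrically, let $t'$ be the last node of a false run that meets all the $h'$-th runs.
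\end{proof}

The algorithm guesses $\pi$, $s'$, and $t'$, and applies Lemma~\ref{lem:linked}. It guesses a $q$-linked pair $(T,F)$ with $T$ true and $F$ false, and the values of $\alpha$ on the variables that occur in $T\cup F$. Together with $\pi$, these are at most $p$ values. Claim~\ref{cl:oracle} extends them to an assignment $\beta$ that violates at most $K$ constraints. At least $q$ arcs of $H^*$ leave $X_\beta$. At most $\Delta K$ of them belong to constraints, and the others are extra arcs. So $\beta$ has more than $N_0$ exceptions. If no branch produces such a $\beta$, the order is $N$-good.
\end{proof}

Applying Theorem~\ref{thm:cc} with $\pi=\emptyset$, we obtain the following.

\begin{corollary}\label{cor:lists}
In FPT time one can compute an order and a family of admissible list functions with the following property. If $|Z|\le k$ and $I-Z$ is satisfiable, then $(I-Z,L)$ has a solution for some $L$ in the family.
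\end{corollary}

\section{The Algorithm}\label{sec:algo}

Let $\Gamma$ be tame and conservative, and let it contain equality. Let $Z$ be a set of minimum weight among those with $|Z|\le k$ and $I-Z$ satisfiable. We may assume that $Z$ exists and is nonempty, since every set that we output can be checked in polynomial time. By Corollary~\ref{cor:lists}, guess an admissible $L$ such that $(I-Z,L)$ has a solution. Among its solutions, let $\alpha$ be one that violates the fewest unary projections $R_i(x_i)$ of constraints of $Z$. The words true, false, and dirty now refer to $\alpha$.

\subsection{Candidates and roles}

Put $H=H(I,L)$ and $K=\Delta k$. At most $K$ arcs are dirty, and they all belong to constraints of $Z$. Guess a ruler system that satisfies Lemma~\ref{lem:rulers} for $X_\alpha$, with closed set $X^*$. Let $z_1,\ldots,z_\kappa\in Z$ be the constraints to which the ticks leaving $X^*$ belong. There is at least one ruler, as otherwise $I$ would be satisfiable by Lemma~\ref{lem:decisive}.

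Guess $\kappa$ and the relation of every $z_h$. For every ruler, guess the shape of its tick that leaves $X^*$ and the index $h$ of the constraint to which this tick belongs. We call the ruler a \emph{role} of $h$. A constraint is a \emph{candidate} for $h$ if:
\begin{itemize}
\item it has the same relation as $z_h$;
\item for every role of $h$, its arc of the guessed shape is a tick of that role and leaves some closed set;
\item there is no conflict among these ticks.
\end{itemize}
Let $U_h$ be the set of candidates, so that $z_h\in U_h$. Every role of $h$ orders $U_h$ linearly. A \emph{selection} consists of one candidate for every $h$, with no conflict among their ticks. The constraints $z_1,\ldots,z_\kappa$ form a selection. Conversely, the ticks of any selection form an $st$-cut, so deleting the selection makes $I$ satisfiable by Lemma~\ref{lem:decisive}. It remains to find a selection of minimum weight.

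\subsection{Removing grids}

\begin{lemma}\label{lem:irrelevant}
There is a bounded $M_0$ with the following property. Suppose we are given an $M_0\times M_0$ array of distinct candidates in $U_h$, such that one role of $h$ orders them row by row and another column by column. Then in FPT time we can find an entry that is different from $z_h$.
\end{lemma}
\begin{proof}
First pass to a large subarray that is homogeneous for the comparisons in all roles of $h$. Two entries in different rows and columns are in one of two relative positions, and a role treats each position uniformly. Hence it compares all such pairs by their rows, or all of them by their columns, in increasing or decreasing order. By transitivity and homogeneity, the rule extends to all pairs in different rows, respectively different columns. Call the role \emph{horizontal} in the first case and \emph{vertical} in the second. Both kinds occur. We write $c_{ij}$ for the entries, with indices starting from $0$. The following definitions are for horizontal roles; transposing the array gives those for vertical roles.

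\medskip\noindent\emph{Probes.}
For a row $l$ and a horizontal role, take the smallest and the largest closed set left by the tick of $c_{l0}$ on that role. This gives an indexed family $\mathcal{C}_l$ of at most $2K$ closed sets, each monotone in $l$. The ticks that leave these sets are the \emph{gates} of $l$. A gate is indexed by a member of $\mathcal C_l$ and a ruler. For $l<l'$, let $\Reg(l,l')$ be the union of the symmetric differences of corresponding members of $\mathcal C_l$ and $\mathcal C_{l'}$. By monotonicity, a node lies in at most $2K$ of the sets $\Reg(l,l+2)$ with $l$ even.

From now on we treat every shortcut as a single arc. It never leaves a closed set. If it avoids $s$ and $t$, its relation is the composition of the relations along it. The shortcuts of one ruler are arc-disjoint, so at most $K+K^2$ arcs and shortcuts are dirty.

A \emph{probe} for $(l,l',c)$ is a directed walk in this graph with at least two arcs, such that:
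\begin{itemize}
\item its first and last arcs are gates of $l$ or of $l'$;
\item its inner nodes lie in $\Reg(l,l')$;
\item between $1$ and $2^{|D|}$ of its arcs are \emph{marked}, and these belong to $c$.
\end{itemize}
The marked arcs split the probe into \emph{segments}, which may be empty. The relation of a segment is the composition of the relations along it. The \emph{type} of a probe records the shapes of the marked arcs, the relations of the segments, and, for each of the two gates, its index and whether it is a gate of $l$ or of $l'$.

The number of types is bounded. The existence of a probe of a given type is a reachability question in the product of the graph with a finite automaton. It depends only on the three entries $c_{l0}$, $c_{l'0}$, and $c$, and it is defined in the same way for any three entries. So we can pass to a subarray, indexed by $0,\ldots,2\mu$, in which the set of types of probes for $(l,l',c_{ij})$ is the same for all $l<i<l'$ and $j>0$. We require the same for the vertical roles. Here $\mu$ is bounded and sufficiently large.

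We output $z=c_{\mu\mu}$. Suppose for a contradiction that $z=z_h$, and write $z=R(x_1,\ldots,x_r)$.

\begin{claim}\label{cl:probe}
Let $\rho$ be an $st$-walk of arcs and shortcuts. Suppose that every arc of $\rho$ that leaves $X^*$ is the tick of $z$ on a horizontal role, and let $l<\mu<l'$. Then $\rho$ has a subwalk from a true node to a false node that has at least two arcs, starts and ends with gates of $l$ or $l'$, has its inner nodes in $\Reg(l,l')$, and contains an arc leaving $X^*$.
\end{claim}
\begin{proof}
On every horizontal role, one of $c_{l0}$ and $c_{l'0}$ comes before $z$ and the other after it. Let $X^-$ be the intersection of $X^*$ with the largest closed sets of the earlier ticks. Let $X^+$ be the union of $X^*$ with the smallest closed sets of the later ticks. For every horizontal role, $X^*$ contains the smallest closed set of the earlier tick and is contained in the largest closed set of the later tick. Hence $X^+\setminus X^-\subseteq\Reg(l,l')$. The tick of $z$ on a horizontal role has both ends in $X^+\setminus X^-$.

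Take the first node of $\rho$ outside $X^+$, and the subwalk that leads to it from the last preceding node in $X^-$. This subwalk contains an arc leaving $X^*$, and no such arc is its first or last arc. So its first arc leaves one of the other sets defining $X^-$, and is a gate. Likewise its last arc is a gate. Its ends are therefore ruler nodes, the first in $X^*$ and the last outside. By Lemma~\ref{lem:rulers}(a), the first is true and the last is false.
\end{proof}

\noindent\emph{Four corners.}
Since $\mu$ is large, there are $l_0,l_1$ with $l_0+2<\mu<l_1$ such that, for $a\in\{0,1\}$, row $l_a+1$ contains no constraint of $Z$ and no dirty arc has an end in $\Reg(l_a,l_a+2)$. Choose columns $j_0,j_1$ in the same way. Let $r_{ab}\in R$ be the tuple of values of $\alpha$ on the entry in row $l_a+1$ and column $j_b+1$. For a selector $f$ and a tuple $\tau$, write
\[ f^{\mathrm{row}}(\tau)=f(r_{00},r_{01},r_{10},r_{11},\tau),\qquad f^{\mathrm{col}}(\tau)=f(r_{00},r_{10},r_{01},r_{11},\tau). \]

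Consider a probe for $(l_0,l_1+2,z)$ from a true node to a false node. For values $p,q$ and a tuple $u$, let $S(p,u,q)$ state that all segment relations hold when the start has value $p$, the end has value $q$, and the ends of the marked arcs take their values from $u$. The relation $S$ is preserved by all polymorphisms.

By homogeneity, the entry that defines $r_{ab}$ has a probe of the same type for the rows $(l_a,l_a+2)$. This probe has no dirty arc, and its two gates do not depend on $b$. Let $p_a$ and $q_a$ be the values of $\alpha$ at its ends. Then
\begin{equation}\label{eq:corners}
S(p_a,r_{ab},q_a)\qquad\text{for all }a,b\in\{0,1\}.
\end{equation}
Each gate of the probe of $z$ is a gate of $l_0$ or of $l_1+2$. So it coincides with the corresponding gate for $a=0$ or for $a=1$. Hence the values of $\alpha$ at the ends of the probe of $z$ are $p_\sigma$ and $q_{\sigma'}$ for some $\sigma,\sigma'\in\{0,1\}$. Since this probe leads from a true node to a false one,
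\begin{equation}\label{eq:blocked}
\text{no sequence of values from $p_\sigma$ to $q_{\sigma'}$ satisfies the relations of all its arcs.}
\end{equation}

\begin{claim}\label{cl:split}
If a horizontal role has shape $(i,j,A)$, then there are $\sigma,\sigma'\in\{0,1\}$ such that every selector $f$ satisfies
\[ \bigl(f^{\mathrm{row}}(r_{\sigma\sigma})[i],\ f^{\mathrm{row}}(r_{\sigma'\sigma'})[j]\bigr)\notin R_{ij}. \]
In particular, $f^{\mathrm{row}}(r_{00})$ and $f^{\mathrm{row}}(r_{11})$ differ at both positions $i$ and $j$.
\end{claim}
\begin{proof}
By Lemma~\ref{lem:rulers}(b), there is an $st$-walk that leaves $X^*$ only once, by the tick of $z$ on this role. Apply Claim~\ref{cl:probe} and mark that tick. The resulting probe has two segments. By~\eqref{eq:corners} and the selector identities, $S(p_a,f^{\mathrm{row}}(r_{aa}),q_a)$ holds for $a\in\{0,1\}$. Use the first segment with $a=\sigma$ and the second with $a=\sigma'$. Then~\eqref{eq:blocked} gives the first assertion. The second follows because both tuples $f^{\mathrm{row}}(r_{aa})$ lie in $R$.
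\end{proof}

\begin{claim}\label{cl:disjoint}
No position occurs both in the shape of a horizontal role and in the shape of a vertical role.
\end{claim}
\begin{proof}
Suppose that position $i$ does. Consider the pairs $(r_{ab}[i],r_{ab}[i])$ in the equality relation, and the pair $\tau=(r_{00}[i],r_{11}[i])$. By Claim~\ref{cl:split} and its vertical version, they violate (T2).
\end{proof}

\begin{claim}\label{cl:tau}
For a horizontal role of shape $(i,j,A)$, one can prescribe $\tau[i]$ and $\tau[j]$ so that $f^{\mathrm{row}}(\tau)\notin R$ for every selector $f$.
\end{claim}
\begin{proof}
If $i\ne j$, take $\tau[i]=r_{\sigma\sigma}[i]$ and $\tau[j]=r_{\sigma'\sigma'}[j]$ from Claim~\ref{cl:split}.

Let $i=j$. The tick of $z$ is dirty, so $\alpha(x_i)\notin R_i$. Add to $I-Z$ the projection $R_i(x_i)$ and all unary projections of constraints of $Z$ that $\alpha$ satisfies. By the choice of $\alpha$, this relaxation has no solution within $L$. By Lemma~\ref{lem:decisive}, $H$ has an $st$-path whose only dirty arcs are arcs of the unary step of $z$ at position $i$. There are at most $2^{|D|}$ of them. An arc of this path that leaves $X^*$ is dirty, so it is the tick of $z$ on a role that uses position $i$. That role is horizontal by Claim~\ref{cl:disjoint}.

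Apply Claim~\ref{cl:probe} to this path and mark all dirty arcs of the subwalk. For the resulting probe, $S(p,u,q)$ depends on $u$ only through $u[i]$. Put $\tau[i]=\alpha(x_i)$. The segments have no dirty arcs, so $S(p_\sigma,\tau,q_{\sigma'})$ holds. Together with~\eqref{eq:corners}, this gives $S(p_\sigma,f^{\mathrm{row}}(\tau),q_{\sigma'})$. By~\eqref{eq:blocked}, $f^{\mathrm{row}}(\tau)[i]\notin R_i$.
\end{proof}

Apply Claim~\ref{cl:tau} to one horizontal role, and its vertical version to one vertical role. By Claim~\ref{cl:disjoint}, a single tuple $\tau$ meets both prescriptions. Then $f^{\mathrm{row}}(\tau)\notin R$ and $f^{\mathrm{col}}(\tau)\notin R$ for every selector $f$. This contradicts (T2).
\end{proof}

For every two roles of every $h$, use Theorem~\ref{thm:GM} to search for an $M_0\times M_0$ array that one role orders lexicographically by $(i,j)$ and the other by $(j,i)$. Whenever there is one, remove from $U_h$ the entry given by Lemma~\ref{lem:irrelevant}. An $M_0^2$-grid contains such an array. So in the end $z_h$ is still in $U_h$, and no two roles of $h$ form an $M_0^2$-grid on $U_h$.

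\subsection{Dynamic programming}

\begin{lemma}\label{lem:dp}
If, for every $h$, no two roles of $h$ form an $M_0^2$-grid on $U_h$, then a selection of minimum weight can be found in FPT time.
\end{lemma}
\begin{proof}
The case $\kappa=1$ is trivial. Let $U$ be the disjoint union of the sets $U_h$. Take a role $P$ of $h$ and a role $P'$ of $h'\ne h$. For $c\in U_h$, consider the candidates $c'\in U_{h'}$ for which the tick of $c$ on $P$ and the tick of $c'$ on $P'$ form a conflict. They form an initial segment in the order of $P'$, and this segment grows as $c$ moves along $P$. So the two orders can be merged into one, in which this conflict occurs exactly when $c'$ precedes $c$. Append the other sets $U_{h''}$, each in the order of one of its roles.

Doing this for all pairs $(P,P')$ gives a bounded number $\nu$ of linear orders on $U$. The comparisons of two candidates in these orders determine whether their ticks have a conflict.

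We maintain a partition of each order into intervals, starting with singletons. A \emph{part} is a nonempty intersection of a set $U_h$ with one interval from each order. Let $n^*$ be the largest number of intervals in one order. Apply Theorem~\ref{thm:MT} to each $U_h$ and each pair of orders. It shows that the intersection graph of all intervals has bounded degeneracy. A part is determined by an index $h$ and a clique of this graph. So there are at most $\gamma n^*$ parts, for a bounded $\gamma\ge1$.

If $n^*\ge2$, some two consecutive intervals therefore contain at most $3\gamma$ parts together. We merge them and repeat, until every order has one interval. A merge does not increase the number of parts in any other interval. So every interval contains at most $3\gamma$ parts at all times.

Call two parts \emph{adjacent} if they lie in a common interval. This graph has degree at most $3\gamma\nu$. For two nonadjacent parts in different sets $U_h$, either all pairs of their candidates have a conflict or none has. For every connected set $\mathcal S$ of parts from distinct sets $U_h$, store the minimum weight $\opt(\mathcal S)$ of a conflict-free choice of one candidate from each part. The number of such sets is at most a bounded multiple of $|U|$. Initially they are single candidates.

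After a merge, every part is a union of at most two old parts. To compute $\opt(\mathcal S)$, try all choices of one old part within each member of $\mathcal S$. Split the chosen parts into the components of the old adjacency graph. Reject the choice if there is a conflict between two components, and otherwise add their stored values. At the end the parts are $U_1,\ldots,U_\kappa$, and they form a connected set. Its value is the answer.
\end{proof}

In the branch where all guesses are correct, we find a deletion set of size at most $k$ whose weight is at most that of $Z$. This proves the first half of Theorem~\ref{thm:main}.

\section{Hardness}

In this section $\Gamma$ contains equality and all singleton relations, and is not tame.

\subsection{Cells}

A \emph{cell} is an instance with one distinguished constraint, the \emph{switch}, and two \emph{sides}. A side consists of two variables $x,y$ and values $a,\bar a,b,\bar b$. The side is in \emph{state $0$} if $(x,y)=(a,\bar b)$, in \emph{state $1$} if $(x,y)=(\bar a,b)$, and \emph{live} if $(x,y)=(a,b)$. We require the following.
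\begin{itemize}
\item[(C1)] Every combination of states $0$ and $1$ on the two sides extends to a solution of the cell.
\item[(C2)] Some assignment makes both sides live and satisfies all constraints except the switch.
\item[(C3)] No solution of the cell has a live side.
\end{itemize}
These conditions imply $a\ne\bar a$ and $b\ne\bar b$.

\begin{lemma}
There is a cell over $\Gamma$.
\end{lemma}
\begin{proof}
Let $I_\ell$ be the indicator instance~\cite{JCG97}. Its variables are the elements of $D^\ell$, and its solutions are the $\ell$-ary polymorphisms of $\Gamma$. A \emph{pin} is a constraint that fixes one variable.

Suppose that (T1) fails. Then the pins that express the majority identities make $I_3$ unsatisfiable. Any two of them are satisfied by a projection. So a minimal unsatisfiable set of pins contains three pins $x=a$, $y=b$, and $z=c$. Add the other pins of this set to $I_3$. Take two copies of the result that share only $z$, and let $z=c$ be the switch. By minimality, any two of the three pins can be satisfied in one copy. This defines $\bar a$ and $\bar b$ and gives (C1)--(C3).

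Now suppose that (T1) holds and that (T2) fails for $R$, the tuples $r_{ij}$, and $\tau$. In $I_5$, let $z_i$ be the variable $(r_{00}[i],r_{01}[i],r_{10}[i],r_{11}[i],\tau[i])$, and add the constraint $R(z_1,\ldots,z_r)$. The pins that express the selector identities make this instance unsatisfiable. By Theorem~\ref{thm:BP}, two of them already do. The first projection satisfies the instance and all pins of the first identity. The third projection does the same for the second identity. So the two pins are $x=a$ and $y=b$ for some variables
\[ x=(a,a,\bar a,\bar a,a),\qquad y=(\bar b,\bar b,b,b,b). \]
This is the first side. The projection that gives $(z_1,\ldots,z_r)$ the value $r_{ij}$ puts it in state $i$, and the fifth projection makes it live.

Build the second side in a new copy of $I_5$, with $r_{01}$ and $r_{10}$ exchanged. There, the projection to $r_{ij}$ gives state $j$. Join corresponding variables $z_i$ of the two copies by equalities, and keep one constraint $R(z_1,\ldots,z_r)$ as the switch. The projections give (C1) and (C2), and the choice of the pins gives (C3).
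\end{proof}

\subsection{The reduction}

We reduce from \textsc{Multicolored Biclique}. We are given a bipartite graph with classes $U_1,\ldots,U_\kappa$ on one side and $V_1,\ldots,V_\kappa$ on the other, and we seek a biclique with one vertex in each class. This problem is $W[1]$-hard: take two copies of every class of a \textsc{Multicolored Clique} instance~\cite{book}, and join the two copies of a class by the identity matching. Let $E_{ij}$ be the set of edges between $U_i$ and $V_j$, and assume $1\le|E_{ij}|\le n$. Put
\[ C=\kappa^2+1,\qquad B=(4\kappa^2+1)n+1,\qquad k=5\kappa^2,\qquad \omega_0=4\kappa^2CB+\kappa^2. \]
A constraint is \emph{crisp} if it has weight $\omega_0+1$. All constraints below are crisp unless we give their weight.

For every edge, create a cell whose switch has weight $1$. For every $(i,j)$, build a \emph{track} as follows. List $E_{ij}$ as $e_1,\ldots,e_\ell$, sorted by the end in $U_i$ according to a fixed order of $U_i$. Let $a,\bar a,b,\bar b$ be the values of the first side.
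\begin{itemize}
\item Create a \emph{chain} $x_1,\ldots,x_{\ell+1}$ with $x_1=a$ and $x_{\ell+1}=\bar a$. The constraint $x_l=x_{l+1}$ has weight $C(B-l)$.
\item Create a chain $y_0,\ldots,y_\ell$ with $y_0=\bar b$ and $y_\ell=b$. The constraint $y_{l-1}=y_l$ has weight $C(B+l)$.
\item Make $(x_l,y_l)$ equal to the first side of the cell of $e_l$.
\item For $1\le l<\ell$, make $(x_{l+1},y_l)$ equal to the first side of a new, entirely crisp cell.
\end{itemize}
For $u\in U_i$, let $l(u,j)$ be one plus the number of edges of $E_{ij}$ whose end in $U_i$ precedes $u$. Make the variables $x_{l(u,j)}$ of the tracks $(i,j)$ equal for all $j$. Finally, build a second family of tracks in the same way, using the classes $V_j$ and the second sides of the cells.

Suppose there is a biclique. In every track, let $e_p$ be its edge, and cut both chains at index $p$. Then $(x_l,y_l)$ is in state $0$ for $l<p$, live for $l=p$, and in state $1$ for $l>p$. Every pair $(x_{l+1},y_l)$ is in state $0$ or $1$. Moreover, $x_{l(u,j)}=a$ if and only if the chosen vertex of $U_i$ does not precede $u$, so the equalities between tracks hold. By (C1) and (C2), it remains to delete the switches of the $\kappa^2$ chosen edges. In total we delete $k$ constraints of weight $\omega_0$.

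Conversely, consider a deletion set within both budgets. Each of the $4\kappa^2$ chains must be cut. One more cut would bring the weight to at least $C(4\kappa^2+1)(B-n)>\omega_0$. So every chain is cut exactly once. In a track, let $p$ and $q$ be the indices of the cuts in the $x$-chain and the $y$-chain. If $p>q$, then $(x_{q+1},y_q)$ is live, which violates a crisp cell. Hence $p\le q$. The two cuts weigh $2CB+C(q-p)$ and $C>\kappa^2$, so $p=q$ in every track.

Thus every track makes a side of one cell live, and by (C3) the switch of this cell is deleted. At most $\kappa^2$ switches are deleted. So the two tracks of $E_{ij}$ select the same edge. By the equalities between tracks, the selected edges agree on one vertex in each class. They form a biclique. This completes the proof of Theorem~\ref{thm:main}.

\section{Applications}\label{sec:app}

\begin{proof}[Proof of Corollary~\ref{cor:lin}]
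The language is conservative and contains equality, so it suffices to show that it is tame. For a nonconstant tuple $u$ over $\mathbb{Z}_{p^e}$, let $j$ be maximum such that all its entries are congruent modulo $p^j$. Let $\Pi(u)$ be the partition of its positions by their residue modulo $p^{j+1}$. Define
\[
m(u)=\begin{cases}u[2]&\text{if }\Pi(u)=\{\{1\},\{2,3\}\},\\ u[1]&\text{otherwise,}\end{cases}
\qquad
f(u)=\begin{cases}u[3]&\text{if }\Pi(u)=\{\{1,2\},\{3,4,5\}\},\\ u[1]&\text{otherwise.}\end{cases}
\]
A map $x\mapsto ax+c$ either makes a tuple constant or preserves its partition. So $m$ and $f$ commute with all such maps, and hence preserve every equation $ax=c-by$. They return one of their arguments, so they also preserve all unary relations. Thus $m$ is a majority polymorphism and $f$ is a selector.

For a unary relation, (T2) holds because $f$ returns its first or third argument. For an equation $ax=c-by$, put $w_{ij}=a\cdot r_{ij}[1]=c-b\cdot r_{ij}[2]$. At least one of the tuples $(w_{00},w_{01},w_{10},w_{11})$ and $(w_{00},w_{10},w_{01},w_{11})$ does not have the partition $\{\{1,2\},\{3,4\}\}$. On that tuple, $f$ returns $w_{00}$ whatever the fifth argument is. So, for the corresponding order of the tuples $r_{ij}$, both sides of the equation evaluate to $w_{00}$.
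\end{proof}

\end{document}
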